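# The triple correlation of $n^2\alpha$ modulo one at the scale of the mean spacing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the triple correlation of $n^2\alpha \bmod 1$, at the scale of the mean spacing, converges to the Poisson limit in $L^1(d\alpha)$. For almost every $\alpha$, its lower limit equals the Poisson value, and it converges outside a very thin set of $N$. For windows of length $(\log\log N)^{3+\varepsilon}/N$ it converges for almost every $\alpha$ with no exceptional $N$. The shortest windows previously accessible had length $N^{1/4+\varepsilon}/N$. We also give a counterexample to the Diophantine conjecture of Rudnick, Sarnak and Zaharescu on correlations of all orders.

## 1. Introduction

It is conjectured [RS, RSZ] that, for almost every $\alpha$, the sequence $n^2\alpha \bmod 1$ has Poissonian correlations of all orders, and hence exponentially distributed gaps. This is the Berry–Tabor conjecture for the boxed oscillator. The first open case is the triple correlation, which is singled out as a difficult problem in [AHZ].

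Let $\mathcal X_N$ be the set of triples $x=(x_1,x_2,x_3)$ of distinct integers in $[1,N]$, and put
$$\mathbf w(x)=(x_1^2-x_2^2,\;x_2^2-x_3^2).$$
A *test function* is a compactly supported, Riemann integrable function $g:\mathbb R^2\to[0,\infty)$, such as the indicator of a box. For $L\ge1$ define
$$R_N(\alpha;g,L)=\frac1{NL^2}\sum_{x\in\mathcal X_N}\sum_{\mathbf k\in\mathbb Z^2}g\Big(\frac NL\big(\alpha\mathbf w(x)-\mathbf k\big)\Big).$$
The triple correlation is $R_N(\alpha;g)=R_N(\alpha;g,1)$. The Poisson prediction is that it tends to $\int g$.

### Previous results

* Rudnick and Sarnak [RS] proved that the pair correlation is Poissonian for almost every $\alpha$. They observed that their variance method breaks down for the triple correlation.
* Rudnick, Sarnak and Zaharescu [RSZ] obtained all correlations along a subsequence of $N$, for a null set of very well approximable $\alpha$.
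* Technau and Walker [TW] proved that $R_N(\alpha;g,L)\to\int g$ for almost every $\alpha$ when $N^{1/4+\varepsilon}<L<N^{1-\varepsilon}$. Lutsko [Lu] reached the same threshold by another method.
* Lutsko, Rome and Technau [LRT] proved that $n^d\alpha$ has Poissonian $\ell$-point correlations for almost every $\alpha$ when $d>(2\ell)^{4\ell}$. For triples this requires $d>6^{12}$.

To my knowledge, no convergence result for $n^2\alpha$ with $L\le N^{1/4}$ was known on a set of $\alpha$ of positive measure.

### New results

**Theorem 1.** (a) *For every test function $g$,*
$$\int_0^1\Big|R_N(\alpha;g)-\int g\Big|\,d\alpha\longrightarrow0 .$$
*If $g$ is smooth, this integral is $O_g(\log\log N/\log N)$.*

*Moreover, the following hold for almost every $\alpha$.*

(b) *For every test function $g$, we have $\liminf_{N\to\infty}R_N(\alpha;g)=\int g$.*

(c) *There is a set $\mathcal E_\alpha\subset\mathbb N$ with*
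$$\sum_{N\in\mathcal E_\alpha,\ N\le X}\frac1N\le(\log\log X)^3\qquad(X\ge3)$$
*such that, for every test function $g$, we have $R_N(\alpha;g)\to\int g$ as $N\to\infty$ outside $\mathcal E_\alpha$.*

(d) *For every test function $g$ and every $\kappa>3$, we have $R_N(\alpha;g,L)\to\int g$ as $N\to\infty$ through all integers, uniformly for $(\log\log N)^\kappa\le L\le N$.*

The set $\mathcal E_\alpha$ has logarithmic density zero. I do not prove that it can be taken to be empty, and this is exactly what remains of the almost-everywhere conjecture for triple correlations.

Theorem 1 gives the exponential gap law $1-e^{-s}$ to first order at $s=0$. Let $F_N(s)$ be the proportion of gaps between the first $N$ points that are at most $s/N$.

**Corollary.** *For almost every $\alpha$ and all $s>0$, as $N\to\infty$ outside $\mathcal E_\alpha$,*
$$s-s^2/2-o(1)\le F_N(s)\le s+o(1).$$

*Proof.* Let $Y_n$ be the number of points in $(n^2\alpha,n^2\alpha+s/N]$ modulo one. Then $Y_n-\binom{Y_n}2\le 1_{Y_n\ge1}\le Y_n$. Average over $n\le N$, and apply [RS] and Theorem 1(c). ∎

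Rudnick, Sarnak and Zaharescu [RSZ, p. 38] also conjectured an explicit sufficient condition for all correlations to be Poissonian:

$(\ast)$ $\alpha$ is of type $2+\varepsilon$ for every $\varepsilon>0$, and the denominators $q$ of its convergents satisfy $\log\tilde q/\log q\to1$, where $\tilde q$ is the square-free part of $q$.

This conjecture is false.

**Theorem 2.** *There is an irrational $\alpha$ satisfying $(\ast)$ for which*
$$\frac1N\#\big\{(n_1,\dots,n_5)\in[1,N]^5\text{ distinct}:\ \|\alpha(n_i^2-n_{i+1}^2)\|\le1/N\text{ for }1\le i\le 4\big\}$$
*is unbounded as $N\to\infty$.*

This does not contradict the weaker conjecture that $(\ast)$ implies exponentially distributed gaps.

### Method

We sort the terms of $R_N$ by the determinant $D$ of $\mathbf w(x)$ and $\mathbf k$. Typically $D$ has size $N$, and the term is supported where $\alpha=D\omega_x+O(N^{-3}) \bmod 1$, for a phase $\omega_x$ attached to the triple. The obstruction to the variance method comes from $D=0$, and these terms are negligible in $L^1$.

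For the other terms, the large sieve just fails to show that the variance tends to zero. We gain by factoring $D=pD'$ and proving that the dilated phases $p\omega_x$ rarely collide. Collisions give rational points on a quartic threefold. The determinants with no suitable prime factor are few, and their contribution is nonnegative. The use of small prime factors to create a bilinear form goes back to Daboussi and Kátai [K]; see also [BSZ].

Throughout, $N$ is large, $e(t)=e^{2\pi it}$, $\|t\|$ is the distance to the nearest integer, and $\tau$ is the divisor function. Implied constants may depend on $g$ and on an arbitrarily small $\varepsilon>0$, but never on $L$. The one deep input is the following.

**Theorem S** (Salberger [S, Theorem 0.1], in degree 4). *Let $V\subset\mathbb P^n$ be a geometrically integral threefold of degree $4$ over $\mathbb Q$. The number of rational points of height at most $N$ on $V$ that lie on no plane contained in $V$ is $O_{n,\varepsilon}(N^{1205/448+\varepsilon})$, uniformly in $V$.*

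We use the weaker bound $O(N^{2.7})$.

## 2. The triples

For $x\in\mathcal X_N$ write
$$\mathbf w(x)=q_x\mathbf a_x,\qquad r_x=|\mathbf a_x|,$$
where $q_x\ge1$ and $\mathbf a_x\in\mathbb Z^2$ is primitive. Then $q_xr_x\le2N^2$.

**Lemma 3.**

(i) *Each vector equals $\mathbf w(x)$ for $O(N^\varepsilon)$ triples $x\in\mathcal X_N$.*

(ii) *We have $\#\{x\in\mathcal X_N:q_x=q\}\ll\tau(q)^2q^{-3/2}N^3$.*

(iii) *We have $\sum_{x\in\mathcal X_N}1/r_x\ll N^{5/3+\varepsilon}$.*

*Proof.* (i) The first coordinate $(x_1-x_2)(x_1+x_2)$ is nonzero. Its factorization, together with the second coordinate, determines $x$.

(ii) If $q\mid y^2-y'^2$, then $q=q_1q_2$ with $q_1\mid y-y'$ and $q_2\mid y+y'$. Hence there are $O(\tau(q)N^2/q)$ choices of $x_1\ne x_2$. Since $\max(q_1,q_2)\ge\sqrt q$, there are then $O(\tau(q)N/\sqrt q)$ choices of $x_3\ne x_2$.

(iii) If $\mathbf a_x=(a_1,a_2)$, then $a_1a_2(a_1+a_2)\neq0$ and
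$$a_2x_1^2+a_1x_3^2=(a_1+a_2)x_2^2 .$$
For each $x_2$ this has $O(N^\varepsilon)$ solutions, by the standard bound for binary quadratic forms [VW, Lemma 3.5]. So the triples with $r_x\le N^{2/3}$ contribute
$$\ll N^{1+\varepsilon}\sum_{0<|\mathbf a|\le N^{2/3}}|\mathbf a|^{-1}\ll N^{5/3+\varepsilon}.$$
The other triples have $q_x\le2N^{4/3}$. Given $q_x=q$ and $a_1$, there are $O(N^\varepsilon)$ choices of $(x_1,x_2)$ and $O(N^{1+\varepsilon}q^{-1/2})$ choices of $x_3$. Use $1/r_x\le1/|a_1|$ and sum over $a_1$ and $q$. ∎

Partition $\mathcal X_N$ into *blocks*. A block $\mathcal T$ consists of all triples with a given ordering of the three coordinates, a given value $q_x=q$, and $U\le r_x<2U$ for a given $U\in\{1,2,4,\dots\}$. Call the block *large* if $U\ge N^{1.9}$, and *small* otherwise. For a large block put
$$T=|\mathcal T|+N^{2.8}.$$

We have $U\le2N^2/q$, so large blocks have $q\le2N^{0.1}$. Summing first over $U$ and using Lemma 3(ii), we get
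$$\sum_{\mathcal T\text{ large}}(UT)^{1/2}\ll\sum_{q\le2N^{0.1}}\frac N{\sqrt q}\Big(\frac{\tau(q)N^{3/2}}{q^{3/4}}+N^{1.4}\Big)\ll N^{5/2},\tag{1}$$
$$\sum_{\mathcal T\text{ small}}(U|\mathcal T|)^{1/2}\ll\sum_q\min\Big(N^{0.95},\frac N{\sqrt q}\Big)\frac{\tau(q)N^{3/2}}{q^{3/4}}\ll N^{5/2-1/40+\varepsilon}.\tag{2}$$

We now define the phases. Let $\mathbf u_x=\mathbf a_x/r_x$, and let $\mathbf u_x^\perp$ be its rotation by $\pi/2$. Choose $\mathbf b_x\in\mathbb Z^2$ with $\det(\mathbf a_x,\mathbf b_x)=1$. Define $\omega_x\in\mathbb R$ by
$$\mathbf b_x=\omega_x\mathbf a_x+\mathbf u_x^\perp/r_x.\tag{3}$$

## 3. A large sieve for the dilated phases

**Lemma 4.** *Let $x,x'$ lie in one block, and let $1\le s,s'\le B$ be integers with*
$$\|s\omega_x-s'\omega_{x'}\|\le B/U^2 .$$
*Then $s\,\mathbf w(x')=G\,\mathbf w(x)$ for an integer $2\times2$ matrix $G$ with entries of modulus at most $8B$. If $U>12B$, then $\det G\ne0$, and $x=x'$ implies $s=s'$.*

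*Proof.* Drop the subscript $x$, and use primes for the data of $x'$.

Let $n$ be an integer and let $j$ be an integer nearest to $n\omega$. Since $\mathbf a,\mathbf b$ is a basis of $\mathbb Z^2$, there is $\mathbf m\in\mathbb Z^2$ with $\mathbf m\cdot\mathbf a=n$ and $\mathbf m\cdot\mathbf b=j$. By (3), $\mathbf m\cdot\mathbf u^\perp=r(j-n\omega)$. Thus every integer $n$ can be written as
$$n=\mathbf m\cdot\mathbf a,\qquad|\mathbf m|\le|n|/r+r\|n\omega\|.\tag{4}$$

By (3) for $x'$, each coordinate $a_i'$ of $\mathbf a'$ satisfies $\|a_i'\omega'\|\le1/U$. So $n=sa_i'$ has $|n|\le2BU$ and
$$\|n\omega\|\le|a_i'|\,\|s\omega-s'\omega'\|+s'\|a_i'\omega'\|\le3B/U.$$
By (4), $sa_i'=\mathbf m_i\cdot\mathbf a$ with $|\mathbf m_i|\le8B$. Let $G$ have rows $\mathbf m_1,\mathbf m_2$. Then $s\mathbf a'=G\mathbf a$, and multiplying by $q$ gives the first claim.

Suppose $U>12B$. If $\det G=0$, the primitive vector $\mathbf a'$ is parallel to a nonzero column of $G$. Then $r'\le12B$, a contradiction. If $x=x'$, apply (4) to $n=s-s'$. It gives $|\mathbf m|\le3B/U<1$, so $n=0$. ∎

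**Lemma 5.** *Let $s\ge1$ be an integer and $G$ an integer matrix with $\det G\ne0$. Each block contains $O(N^{2.7})$ pairs $x\ne x'$ with $s\,\mathbf w(x')=G\,\mathbf w(x)$, uniformly in $s$ and $G$.*

*Proof.* The two equations define a subscheme $V\subset\mathbb P^5$. They have the form $\sum_{i=1}^6\boldsymbol\lambda_iy_i^2=0$ with $\boldsymbol\lambda_i\in\mathbb Z^2$. The first three vectors $\boldsymbol\lambda_i$ are pairwise independent, and so are the last three.

The Jacobian has columns $2y_i\boldsymbol\lambda_i$. Where its rank is less than $2$, at most two coordinates are nonzero, and $V$ has only finitely many such points. So $V$ is a complete intersection of dimension $3$ with finitely many singular points. Two distinct components over $\mathbb C$ would meet in at least a curve of singular points, so $V$ is geometrically irreducible. A generically smooth complete intersection is reduced. Hence $V$ is geometrically integral of degree $4$.

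If two triples in one block are proportional, then they are equal, because they have the same $q$. So distinct pairs $(x,x')$ give distinct rational points of $V$, of height at most $N$. By Theorem S, it suffices to show that a pair lying on a plane in $V$ has $x=x'$.

Let $\Pi\subset\mathbb C^3\times\mathbb C^3$ be the three-dimensional subspace corresponding to such a plane. Suppose that $(v,0)\in\Pi$ with $v\ne0$. Then $\mathbf w(x+tv)=\mathbf w(x)$ for all $t$. This gives $v_1^2=v_2^2=v_3^2$ and $v_1x_1=v_2x_2=v_3x_3$, so $x_1^2=x_2^2=x_3^2$, which is false. In the same way, $\Pi$ contains no nonzero vector $(0,v)$.

Therefore $\Pi$ is the graph of an invertible linear map $M$, and $s\,\mathbf w(My)=G\,\mathbf w(y)$ for all $y\in\mathbb C^3$. So $M$ permutes the four zeros $(\pm1:\pm1:1)$ of $\mathbf w$ in $\mathbb P^2$. A projective transformation is determined by its action on these four points, and signed permutation matrices realize all $24$ permutations of them. Thus $M$ is a scalar multiple of a signed permutation matrix.

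The triples $x$ and $x'=Mx$ have positive coordinates in the same order. They are therefore proportional, and hence equal. ∎

Given a block $\mathcal T$ and coefficients $|c_x|\le1$, write
$$W(k)=\sum_{x\in\mathcal T}c_x\,e(k\omega_x).$$
Put $B=N^{1/100}$ from now on.

**Proposition 6.** (i) *For every block and every $K\ge U^2$,*
$$\sum_{1\le k\le K}|W(k)|^2\ll N^\varepsilon K|\mathcal T|.$$
(ii) *For every large block, every set $\mathcal S$ of integers in $[1,B]$, and every $K\ge U^2/B$,*
$$\sum_{1\le k\le K}\Big|\sum_{s\in\mathcal S}W(sk)\Big|^2\ll K|\mathcal S|\,T.$$

*Proof.* Majorize $1_{[0,1]}$ by a nonnegative Schwartz function whose Fourier transform is supported in $[-\frac12,\frac12]$. For $K\geq1$, real $\theta_\nu$ and $|c_\nu|\le1$, Poisson summation gives
$$\sum_{1\le k\le K}\Big|\sum_\nu c_\nu e(k\theta_\nu)\Big|^2\ll K\,\#\{(\nu,\nu'):\|\theta_\nu-\theta_{\nu'}\|\le1/K\}.$$

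For (i), apply Lemma 4 with $1$ in place of $B$, and then Lemma 3(i). Each $x$ has $O(N^\varepsilon)$ partners $x'$.

For (ii), we count $(s,x,s',x')$ with $\|s\omega_x-s'\omega_{x'}\|\le B/U^2$. By Lemma 4, those with $x=x'$ have $s=s'$, so there are $|\mathcal S||\mathcal T|$ of them. For the others, there are $O(|\mathcal S|B^5)$ choices of $(s,s',G)$. Lemma 5 bounds their number by $O(|\mathcal S|N^{2.75})$. ∎

## 4. Summing over the determinant

Put
$$C_0=2^{3001},\qquad A=C_0+8,\qquad z=(\log N)^A,\qquad Z=N^{1/300},\qquad\rho=\frac{\log\log N}{\log N}.$$
Partition $\mathbb Z$ into three sets:

* $\mathcal D_0=\{0\}$;
* $\mathcal D_1$, the nonzero integers with a prime factor in $(z,Z]$;
* $\mathcal D_2$, the remaining integers.

The standard upper bound sieve gives, for all $Y>0$,
$$\#\{D\in\mathcal D_2:|D|\le Y\}\ll Y\frac{\log z}{\log Z}+Z^2\ll\rho Y+Z^2.\tag{5}$$

We also need a divisor inequality of van der Corput and Landreau [La]:
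$$\tau(k)\ll\sum_{d\mid k,\ d\le Z}\tau(d)^{3001}\qquad(1\le k\le N^5).\tag{6}$$
To prove it, write $k$ as a product of as few factors as possible, each either prime or at most $Z$. At most one factor is $\le\sqrt Z$, so there are at most $3001$ factors. Submultiplicativity of $\tau$ gives (6). Recall also that $\sum_{d\le Z}\tau(d)^{3001}/d\ll(\log N)^{C_0}$.

For a block $\mathcal T$ and $\nu\in\{1,2\}$, define
$$\Sigma_\nu(H,Y)=\sup_{|c_x|\le1}\ \sup_{y\le Y}\ \sum_{1\le\ell\le H}\Big|\sum_{\substack{D\in\mathcal D_\nu\\1\le D\le y}}W(\ell D)\Big|^2 .$$

**Proposition 7.** *Let $K=HY\ge U^2$. For every block,*
$$\Sigma_\nu(H,Y)\ll(NK)^\varepsilon\,YK|\mathcal T|.\tag{7}$$
*If the block is large, $Y\ge Z^3$ and $K\le N^5$, then*
$$\Sigma_1(H,Y)\ll YKT(\log N)^{-6},\tag{8}$$
$$\Sigma_2(H,Y)\ll YKT\,\frac{(\log\log N)^2}{\log N}.\tag{9}$$

*Proof of (7).* Apply Cauchy–Schwarz in $D$, put $k=\ell D$, and use the divisor bound and Proposition 6(i).

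*Proof of (8).* Each positive $D\in\mathcal D_1$ is uniquely of the form $pD'$, where $p\in(z,Z]$ is prime and $D'$ has no prime factor in $(z,p)$. Split the primes into ranges $(P,2P]\cap(z,Z]$ with $P=2^jz$. Let $\Sigma^{(P)}$ denote the sum being estimated, with $p$ restricted to one range.

List the primes in this range as $p_1<\dots<p_n$. For a given $D'$, the admissible primes form an initial segment of this list, and the segment is empty unless $D'\le Y/P$. Cauchy–Schwarz in $D'$ gives
$$\Sigma^{(P)}\le\frac YP\sum_{k\le K/P}\tau(k)\max_{m\le n}\Big|\sum_{i\le m}W(p_ik)\Big|^2.$$

Let $\mathcal I$ be the family of sets $\{p_i:h2^t<i\le(h+1)2^t\}$ with integers $h,t\ge0$ and $(h+1)2^t\le n$. Every initial segment is a disjoint union of $O(\log N)$ members of $\mathcal I$, and $\sum_{I\in\mathcal I}|I|\ll P\log N$. By (6),
$$\Sigma^{(P)}\ll\frac{Y\log N}P\sum_{I\in\mathcal I}\sum_{d\le Z}\tau(d)^{3001}\sum_{k\le K/(dP)}\Big|\sum_{p\in I}W(dpk)\Big|^2.$$

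Here $dp\le Z^2\le B$ and $K/(dP)\ge U^2/B$. So Proposition 6(ii) bounds the sum over $k$ by $O(K|I|T/(dP))$. Hence
$$\Sigma^{(P)}\ll YKT(\log N)^{C_0+2}/P.$$
Summing the square roots over $P=2^jz$ proves (8).

*Proof of (9).* Let $\tau^*(k)$ count the positive divisors of $k$ in $\mathcal D_2$. By Cauchy–Schwarz and (5), the sum being estimated is
$$\ll\rho Y\sum_{k\le K}\tau^*(k)|W(k)|^2.$$

Let $k_z$ be the largest divisor of $k$ composed of primes $\le z$. Since $k$ has at most $1500$ prime factors exceeding $Z$, we have $\tau^*(k)\ll\tau(k_z)$. If $k_z>Z$, then $k_z$ has a divisor in $(Z/z,Z]\subset(\sqrt Z,Z]$. In all cases, therefore,
$$\tau^*(k)\ll\sum_{d\mid k_z,\ d\le Z}\big(1+N^\varepsilon1_{d>\sqrt Z}\big).$$

Proposition 6(ii) with $\mathcal S=\{d\}$ gives $\sum_{k\le K,\,d\mid k}|W(k)|^2\ll KT/d$ for $d\le Z$. Let $\sum'$ denote a sum over integers composed of primes $\le z$. Then $\sum'1/d\ll\log z\ll\log\log N$. With $\sigma=1/(2A)$, we also have
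$$\sideset{}{'}\sum_{d>\sqrt Z}\frac1d\le Z^{-\sigma/2}\prod_{p\le z}(1-p^{\sigma-1})^{-1}\le Z^{-\sigma/2}\exp\big(O(z^\sigma\log\log z)\big)=N^{-\sigma/600+o(1)}.$$
Taking $\varepsilon<\sigma/600$ proves (9). ∎

## 5. Decomposition of the triple correlation

Write $\overline F=\int_0^1F(\alpha)\,d\alpha$. Norms are taken with respect to $d\alpha$ on $[0,1]$.

**Proposition 8.** *Let $g$ be a smooth test function and let $L\ge1$. Then*
$$R_N(\alpha;g,L)=\int g+E(\alpha)+Q(\alpha)-\overline Q,$$
*where $Q\ge0$ and*
$$\|E\|_1\ll(\log N)^{-3},\qquad\overline Q\ll\frac{\log\log N}{\log N},\qquad\|Q-\overline Q\|_2^2\ll\frac{(\log\log N)^2}{L\log N}.$$

*Proof.* Put $\delta=L/N$. For a given $x$, whose subscript we drop, write $\mathbf k=j\mathbf a+D\mathbf b$ with $j,D\in\mathbb Z$. Thus $D=\det(\mathbf a,\mathbf k)$. By (3),
$$\alpha\mathbf w-\mathbf k=(q\alpha-D\omega-j)\,r\,\mathbf u-(D/r)\,\mathbf u^\perp.$$
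Let $S_\nu\ge0$ be the part of $R_N$ with $D\in\mathcal D_\nu$, so that $R_N=S_0+S_1+S_2$.

For a unit vector $\mathbf u$, put
$$\Psi(\xi,y,\mathbf u)=\int_{\mathbb R}g(t\mathbf u-y\mathbf u^\perp)\,e(-\xi t)\,dt.$$
This function is smooth and vanishes unless $y=O(1)$. It decays rapidly in $\xi$, as do all its derivatives. Poisson summation in $j$ gives
$$S_\nu(\alpha)=\frac1{LN^2}\sum_{x\in\mathcal X_N}\frac1{r_x}\sum_{D\in\mathcal D_\nu}\sum_{\ell\in\mathbb Z}\Psi\Big(\frac{\ell\delta}{r_x},\frac D{\delta r_x},\mathbf u_x\Big)e\big(\ell(q_x\alpha-D\omega_x)\big).\tag{10}$$

**Step 1: the means.** These are the terms with $\ell=0$. The function $y\mapsto\Psi(0,y,\mathbf u)$ has integral $\int g$ and uniformly bounded variation. So
$$\sum_{D\in\mathbb Z}\Psi\Big(0,\frac D{\delta r},\mathbf u\Big)=\delta r\int g+O(1).$$
Lemma 3(iii) gives $N^{-2}\sum_x1/r_x\ll N^{-1/4}$. Together with (5), this yields
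$$\overline{R_N}=\int g+O(N^{-1/4}),\qquad\overline{S_0}\ll N^{-1/4},\qquad\overline{S_2}\ll\rho+Z^2N^{-1/4}\ll\rho.\tag{11}$$

**Step 2: separating the variables.** Let $\nu\in\{1,2\}$. Let $F_{\mathcal T}$ be the part of (10) with $x\in\mathcal T$ and $\ell\ne0$, so that $S_\nu-\overline{S_\nu}=\sum_{\mathcal T}F_{\mathcal T}$.

Fix $\chi\in C_c^\infty(\mathbb R^2\setminus\{0\})$ equal to $1$ on $1\le|\mathbf v|\le2$, and put
$$\Phi(\xi,y,\mathbf v)=\frac{\chi(\mathbf v)}{|\mathbf v|}\,\Psi\Big(\frac\xi{|\mathbf v|},\frac y{|\mathbf v|},\frac{\mathbf v}{|\mathbf v|}\Big).$$
This is a Schwartz function on $\mathbb R^4$, and it vanishes for $|y|\ge C$, where $C=C(g)\ge1$. We have
$$F_{\mathcal T}(\alpha)=\frac1{LN^2U}\sum_{\ell\ne0}e(\ell q\alpha)\sum_{D\in\mathcal D_\nu}\sum_{x\in\mathcal T}\Phi\Big(\frac{\ell\delta}U,\frac D{\delta U},\frac{\mathbf a_x}U\Big)e(-\ell D\omega_x).$$

Let $\phi$ be the Fourier transform of $-\partial_y\Phi$ in the variable $\mathbf v$. Then $\phi(\xi,t,\boldsymbol\zeta)\ll(1+|\xi|)^{-3}(1+|\boldsymbol\zeta|)^{-3}$. For $y>0$,
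$$\Phi(\xi,y,\mathbf v)=\int_0^C\!\!\int_{\mathbb R^2}1_{y\le t}\;\phi(\xi,t,\boldsymbol\zeta)\,e(\boldsymbol\zeta\cdot\mathbf v)\,d\boldsymbol\zeta\,dt,$$
and there is an analogous formula for $y<0$.

Insert these formulas and treat the four sign combinations of $(\ell,D)$ separately. The factors $e(\boldsymbol\zeta\cdot\mathbf a_x/U)$, or their conjugates, serve as the coefficients $c_x$. Parseval's identity, Minkowski's inequality and a dyadic decomposition in $\ell$ give
$$\|F_{\mathcal T}\|_2\ll\frac1{LN^2U}\sum_{i\ge0}2^{-3i}\,\Sigma_\nu\big(2^iU/\delta,\;C\delta U\big)^{1/2}.\tag{12}$$

**Step 3: summing the blocks.** In the $i$-th term of (12) we have $Y=C\delta U$ and $K=C2^iU^2\geq U^2$. Hence
$$\frac{(YK)^{1/2}}{LN^2U}=C\,2^{i/2}L^{-1/2}N^{-5/2}U^{1/2}.$$
By (7) and (2), the small blocks contribute $O(L^{-1/2}N^{-1/40+\varepsilon})$ in total.

Now consider the large blocks. Terms with $K>N^5$ have $2^i\gg N$, so by (7) and (1) they contribute $O(L^{-1/2}N^{-1})$. For the other terms, $Y\ge N^{0.9}\ge Z^3$, so (8) and (9) apply. Summing with (1), we obtain
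$$\|S_1-\overline{S_1}\|_2\ll(\log N)^{-3},\qquad\|S_2-\overline{S_2}\|_2^2\ll\frac{(\log\log N)^2}{L\log N}.\tag{13}$$

Take $Q=S_2$ and
$$E=\Big(\overline{R_N}-\int g\Big)+(S_0-\overline{S_0})+(S_1-\overline{S_1}).$$
Since $S_0\ge0$, the proposition follows from (11) and (13). ∎

## 6. Proof of Theorem 1

For smooth $g$, part (a) follows at once from Proposition 8. For general $g$, approximate from above and below by smooth test functions.

**Reduction to a grid.** Fix a countable family $\mathcal G$ of smooth test functions with the following property. For every test function $g$ and every $\eta>0$, there are $g^\pm\in\mathcal G$ and a rational $\lambda\in(1,1+\eta)$ such that
$$\int(g^+-g^-)<\eta,\qquad g^-(\mathbf t)\le g(\mu\mathbf t)\le g^+(\mathbf t)\quad(\mathbf t\in\mathbb R^2,\ \lambda^{-3}\le\mu\le\lambda^3).$$
Smoothings of step functions with rational data provide such a family.

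Put $N_j=\lceil\lambda^j\rceil$ and $L_i=\lambda^i$. If $j$ is large, $N_j\le N\le N_{j+1}$ and $L_i\le L<L_{i+1}$, then positivity gives
$$\lambda^{-4}R_{N_j}(\alpha;g^-,L_i)\le R_N(\alpha;g,L)\le\lambda^4R_{N_{j+1}}(\alpha;g^+,L_i).\tag{14}$$
If $L\le N$, then $i\le j+2$.

**Three convergent series.** Fix $h\in\mathcal G$ and rationals $\lambda>1$ and $\kappa'>3$. Let $E_{j,i}$ and $Q_{j,i}$ be the functions given by Proposition 8 for $R_{N_j}(\cdot\,;h,L_i)$. Consider the following series, taken over large $j$:
$$\sum_j\sum_{0\le i\le j+2}|E_{j,i}(\alpha)|,\qquad\sum_j\frac{Q_{j,0}(\alpha)}{(\log j)^{5/2}},\qquad\sum_j\ \sum_{i:\,L_i\ge(\log j)^{\kappa'}}|Q_{j,i}(\alpha)-\overline{Q_{j,i}}|^2.$$
Their integrals are bounded by constant multiples of
$$\sum_j\frac1{j^2},\qquad\sum_j\frac1{j(\log j)^{3/2}},\qquad\sum_j\frac1{j(\log j)^{\kappa'-2}},$$
respectively. So for almost every $\alpha$ all three series converge, for all choices of $h,\lambda,\kappa'$. Fix such an $\alpha$.

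**The lower bound.** We have $E_{j,0}(\alpha)\to0$, $Q_{j,0}(\alpha)\ge0$ and $\overline{Q_{j,0}}\to0$. Hence $\liminf_j R_{N_j}(\alpha;h)\ge\int h$. Using (14) and letting $\eta\to0$, we get
$$\liminf_{N\to\infty}R_N(\alpha;g)\ge\int g.\tag{15}$$

**Parts (b) and (c).** For $h,\lambda$ as above and $m\in\mathbb N$, call $j$ *bad* if $Q_{j,0}(\alpha)>1/m$. By the second series, there are $O((\log J)^{5/2})$ bad $j\le J$, where the constant may depend on $\alpha,h,\lambda,m$. The integers in the intervals $[N_{j-1},N_j]$ with $j$ bad therefore form a set whose reciprocal sum up to $X$ is $O((\log\log X)^{5/2})$.

Enumerate these countably many sets as $\mathcal E_1,\mathcal E_2,\dots$. After deleting finitely many elements from $\mathcal E_k$, its reciprocal sum up to $X$ is at most $2^{-k}(\log\log X)^3$ for all $X\ge3$. Let $\mathcal E_\alpha$ be the union of the resulting sets.

The upper bound in (14) now gives $\limsup_{N\notin\mathcal E_\alpha}R_N(\alpha;g)\le\int g$. Together with (15), this proves (c), and hence (b).

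**Part (d).** Choose a rational $\kappa'$ with $3<\kappa'<\kappa$. By the first and third series, $R_{N_j}(\alpha;h,L_i)\to\int h$ uniformly for $i\le j+2$ with $L_i\ge(\log j)^{\kappa'}$. If $L\ge(\log\log N)^\kappa$ in (14), then $L_i\ge(\log(j+1))^{\kappa'}$ for large $N$. So (14) gives (d). ∎

## 7. Proof of Theorem 2

As in [RSZ], the divergence comes from rational approximations with square denominators. The new point is that these approximations need not be convergents, so $(\ast)$ does not exclude them.

**A set on which $(\ast)$ holds.** For $q\ge3$, put $\psi(q)=1/q$ if $s^2\mid q$ for some $s\ge(\log q)^2$. Otherwise put $\psi(q)=1/(q\log^2q)$. There are $O(X/\log^2X)$ integers of the first kind in $[X,2X]$, so $\sum\psi(q)<\infty$.

Let $\mathcal B_q=\{\alpha\in\mathbb R/\mathbb Z:\|q\alpha\|<\psi(q)\}$. Choose $q_0$ so that the compact set
$$\mathcal K=(\mathbb R/\mathbb Z)\setminus\bigcup_{q\ge q_0}\mathcal B_q$$
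has positive measure. Every $\alpha\in\mathcal K$ is irrational and of type $2+\varepsilon$ for all $\varepsilon>0$. The denominators of its convergents satisfy $\|q\alpha\|<1/q$, so those with $q\ge q_0$ have $\tilde q\ge q/(\log q)^4$. Thus $(\ast)$ holds on $\mathcal K$.

**Measures near fractions with square denominator.** For a prime $v$, put
$$\eta=v^{-1.9},\qquad\mathcal O_v=\{\alpha:\|v^2\alpha\|<\eta\}.$$
Let $\mu_v$ be the law of $\alpha=(a+t)/v^2$, where $a$ is a uniform reduced residue modulo $v^2$, and $t$ is independent and uniform on $(-\eta,\eta)$. This measure is absolutely continuous and concentrated on $\mathcal O_v$. It tends weakly to Lebesgue measure as $v\to\infty$.

Fix $q$, and put $\gamma=\gcd(q,v^2)/v^2$ and $\beta=q\eta/v^2$. Suppose that $v^2\nmid q$. Then $qa/v^2$ takes only nonzero values in $\gamma\mathbb Z/\mathbb Z$, each with probability at most $2\gamma$. Also $qt/v^2$ is uniform on $(-\beta,\beta)$. Writing $\psi=\psi(q)$, we get
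$$\mu_v(\mathcal B_q)\le2\gamma\sum_{n\ne0}\mathbb P\big(|n\gamma+qt/v^2|<\psi\big)\le4(\psi+\beta)\min(1,\psi/\beta)\le8\psi.$$
If $q=jv^2$, the same calculation applies with the term $n=0$ added. That term is at most $\psi/\beta\le j^{-2}v^{-0.1}$. Hence, for every $M\ge q_0$,
$$\sum_{q>M}\mu_v(\mathcal B_q)\le8\sum_{q>M}\psi(q)+O(v^{-0.1}).$$

Let $I$ be an open interval with $|\mathcal K\cap I|>0$. Apply weak convergence to $I\setminus\bigcup_{q_0\le q\le M}\mathcal B_q$, which is a finite union of intervals, and then let $M\to\infty$. This gives
$$\liminf_{v\to\infty}\mu_v(\mathcal K\cap I)\ge|\mathcal K\cap I|>0.$$
So $\mathcal K\cap I\cap\mathcal O_v$ has positive Lebesgue measure for all large primes $v$.

Let $\mathcal K'\subset\mathcal K$ be the support of Lebesgue measure restricted to $\mathcal K$. We have shown that, for every $V$, the open set $\bigcup_{v>V}\mathcal O_v$ is dense in $\mathcal K'$. By Baire's theorem, some $\alpha\in\mathcal K'$ lies in $\mathcal O_v$ for infinitely many $v$.

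**The cluster.** For such a $v$, put $J=\lfloor v^{0.3}\rfloor$ and $N=vJ$. For $1\le j,j'\le J$,
$$\big\|\alpha\big((vj)^2-(vj')^2\big)\big\|\le J^2v^{-1.9}\le v^{-1.3}\le1/N.$$
So the quantity in Theorem 2 is at least $J(J-1)\cdots(J-4)/N\gg v^{0.2}$, which is unbounded. ∎

## References

[AHZ] C. Aistleitner, M. Hauke, A. Zafeiropoulos, *On sequences with exponentially distributed gaps*, arXiv preprint, December 2023.

[BSZ] J. Bourgain, P. Sarnak, T. Ziegler, *Disjointness of Moebius from horocycle flows*, in: From Fourier Analysis and Number Theory to Radon Transforms and Geometry, Springer, 2013, 67–83.

[K] I. Kátai, *A remark on a theorem of H. Daboussi*, Acta Math. Hungar. 47 (1986), 223–225.

[La] B. Landreau, *A new proof of a theorem of van der Corput*, Bull. London Math. Soc. 21 (1989), 366–368.

[Lu] C. Lutsko, *Long-range correlations of sequences modulo 1*, arXiv:2007.09292.

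[LRT] C. Lutsko, N. Rome, N. Technau, *Poissonian correlations of $\alpha n^d$ mod 1*, arXiv:2605.06974.

[RS] Z. Rudnick, P. Sarnak, *The pair correlation function of fractional parts of polynomials*, Comm. Math. Phys. 194 (1998), 61–70.

[RSZ] Z. Rudnick, P. Sarnak, A. Zaharescu, *The distribution of spacings between the fractional parts of $n^2\alpha$*, Invent. Math. 145 (2001), 37–57.

[S] P. Salberger, *Rational points of bounded height on threefolds*, in: Analytic Number Theory: A Tribute to Gauss and Dirichlet, Clay Math. Proc. 7, Amer. Math. Soc., 2007, 207–216.

[TW] N. Technau, A. Walker, *On the triple correlations of fractional parts of $n^2\alpha$*, Canad. J. Math. 74 (2022), 1347–1384.

[VW] R. C. Vaughan, T. D. Wooley, *Further improvements in Waring's problem*, Acta Math. 174 (1995), 147–240.
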